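\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\rr{\mathbb R}
\def\cc{\mathbb C}
\def\zz{\mathbb Z}
\def\tor{\mathbb T}
\def\mct{\mathcal T}
\def\var{\varepsilon}
\def\la{\lambda}
\def\ii{\mathrm i}
\def\im{\operatorname{Im}}
\def\bb{\mathbf b}

\title{The local Birkhoff Conjecture for ellipsoids\\ of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reflection from an ellipsoid in $\rr^{n+1}$ is an integrable symplectomorphism of the space of oriented lines. The multidimensional Birkhoff Conjecture asserts that no other closed strictly convex hypersurface has this property. We prove its local version in every dimension: an integrable billiard that is $C^{5n+20}$-close to an ellipsoid with distinct axes is an ellipsoid. The first integrals need only be $C^2$-smooth, defined near the boundary of the phase cylinder, and non-degenerate in a sense made precise below. For analytic hypersurfaces, and for planar curves, it suffices that the periodic orbits lying in one compact set of lines come in $n$-parameter families. The proof studies resonant Fourier coefficients of Perline's Hamiltonian function of a deformation of the mirror. We show that they control the deformation up to a compact error, and that they vanish only for deformations tangent to the family of quadrics.
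\end{abstract}

\tableofcontents

\section{Main results: integrable billiards close to an ellipsoid}

A mirror in $\rr^{n+1}$ acts on oriented lines by a symplectomorphism. A.~Plakhov, S.~Tabachnikov and D.~Treschev asked which symplectomorphisms can be produced by mirrors \cite{ptt}. A.~Glutsyuk proved that the reflections from small deformations of a convex mirror, together with their inverses, generate enough maps to approximate every Hamiltonian diffeomorphism of its phase cylinder \cite{gl}. A single reflection, on the contrary, is expected to be very rigid. The oldest statement of this kind is the Birkhoff Conjecture. Its multidimensional form says that the only closed strictly convex mirrors with an integrable reflection are the ellipsoids. Much is now known about it in the plane. In higher dimensions, as far as we know, even its local version was open.

We prove the local version in all dimensions, near every ellipsoid with distinct axes. The result for billiards with first integrals is stated in Subsection 1.1. It is deduced from a result on billiards whose periodic orbits come in families, stated in Subsection 1.2. Both are proved in Section 6.

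As in \cite{gl}, the starting point is R.~Perline's formula for the Hamiltonian function of a deformation of a mirror. We determine all the deformations of an ellipsoid whose Hamiltonian function has no resonant harmonics. This infinitesimal theorem is stated in Subsection 1.3, together with a plan of the proofs. Earlier work and open problems are discussed in Subsection 1.4.

\subsection{Main result: billiards with first integrals}

Let $\gamma\subset\rr^{n+1}$, $n\geq1$, be a closed hypersurface that is strictly convex: its second fundamental form is definite. Its {\it phase cylinder} $\Pi_\gamma$ is the $2n$-dimensional symplectic manifold of oriented lines crossing $\gamma$ transversally. The symplectomorphism $\mct_\gamma:\Pi_\gamma\to\Pi_\gamma$ reflects a line at its {\it exit point}, where it leaves the body bounded by $\gamma$. A {\it collar} is an open subset of $\Pi_\gamma$ containing all the lines that meet $\gamma$ at a sufficiently small angle.

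Consider an ellipsoid with distinct axes,
$$Q=\{\langle Ax,x\rangle=1\},\qquad A=\operatorname{diag}(a_1^{-1},\dots,a_{n+1}^{-1}),\qquad 0<a_1<\dots<a_{n+1}.$$
A convex hypersurface surrounding its center is the {\it graph} $\{(1+F(x))x \ | \ x\in Q\}$ of a function $F$ on $Q$. We call it {\it $\var$-close to $Q$} if
$$\|F\|_{C^r(Q)}\leq\var,\qquad r:=5n+20.$$

By the Jacobi--Chasles Theorem, a generic line is tangent to $n$ of the confocal quadrics $\sum_j x_j^2/(a_j-\la)=1$, and $\mct_Q$ preserves their parameters $\la_0,\dots,\la_{n-1}$. We use only the lines with
\begin{equation}\label{param}
\la_0=s^2,\ \ 0<s<\sqrt{a_1};\qquad \la_i=a_i+(a_{i+1}-a_i)\rho_i^2,\ \ 0<\rho_i<1,\ \ 1\leq i<n.
\end{equation}
For given $s$ and $\rho=(\rho_1,\dots,\rho_{n-1})$ these lines form two invariant Lagrangian tori, interchanged by the reversal of orientation. We choose one of them, continuously in the parameters, and denote it by $L_{s,\rho}$. For $0<\eta<\sqrt{a_1}$ let $U_\eta$ be the union of the tori $L_{s,\rho}$ with $s<\eta$. It is an open set of lines meeting $Q$ at angles $O(\eta)$.

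\begin{definition}
A {\it system of first integrals} on an open set $W\subset\Pi_\gamma$ is a $C^2$-smooth map $\Phi:W\to\rr^n$ such that $\Phi\circ\mct_\gamma=\Phi$ wherever both sides are defined. Its {\it critical points} are the points where $\operatorname{rank}d\Phi<n$. It is {\it tame} if none of its level sets contains an $n$-dimensional torus of critical points.
\end{definition}

\begin{theorem}\label{tmain}
Let $Q\subset\rr^{n+1}$, $n\geq1$, be an ellipsoid with distinct axes. For every $\eta$ there exist a compact set $K\subset U_\eta$ and an $\var>0$ with the following property. Let $\gamma$ be $\var$-close to $Q$. Let $\mct_\gamma$ have a tame system of first integrals on a collar containing $K$, with no critical points in $K$. Then $\gamma$ is an ellipsoid.
\end{theorem}

\begin{remark}
Conversely, every ellipsoid close enough to $Q$ satisfies these conditions, with $\Phi$ formed by the elementary symmetric functions of $\la_0,\dots,\la_{n-1}$. The critical lines of this system lie in coordinate hyperplanes or in confocal quadrics, and in each level set they form a subset of dimension less than $n$. In Theorem \ref{tmain} the integrals are not assumed to commute, to be polynomial in the velocity, or to be close to those of $Q$.
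\end{remark}

\subsection{Main results for rationally integrable billiards}

\begin{definition}
We say that $\gamma$ is {\it rationally integrable} on a set $K\subset\Pi_\gamma$ if every periodic point of $\mct_\gamma$ whose orbit lies in $K$ belongs to a topologically embedded open $n$-dimensional ball of fixed points of $\mct_\gamma^q$, where $q$ is its period.
\end{definition}

\begin{remark}\label{rint}
A system of first integrals defined near $K$ and having no critical points in $K$ makes $\gamma$ rationally integrable on $K$. Indeed, near the periodic point the local Hamiltonian flows of the $n$ integrals commute with $\mct_\gamma^q$, and their compositions sweep out the required ball.
\end{remark}

The {\it elliptic coordinates} $u_0\leq a_1\leq u_1\leq a_2\leq\dots\leq u_n\leq a_{n+1}$ of a point are the parameters of the confocal quadrics through it. On $Q$ one has $u_0=0$. For $0<b<1$ define the {\it belt}
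$$B_b=B_b(Q):=\{x\in Q \ | \ u_i\leq a_i+(a_{i+1}-a_i)b^2 \ \text{ for } 1\leq i<n\}.$$
It is the set of exit points of the lines in $L_{s,\bb}$, where $\bb:=(b,\dots,b)$. As $b\to0$, it shrinks to the {\it principal ellipse} $E:=Q\cap\{x_1=\dots=x_{n-1}=0\}$. As $b\to1$, the belts exhaust an open dense subset of $Q$. For $n=1$ the parameter $\rho$ is absent and $B_b=E=Q$.

\begin{theorem}\label{tbelt}
Let $Q$ be an ellipsoid with distinct axes. For every $\eta$ and every $b\in(0,1)$ there exist a compact set $K\subset U_\eta$ and an $\var>0$ with the following property. Every hypersurface that is $\var$-close to $Q$ and rationally integrable on $K$ contains the belt $B_b(Q')$ of some ellipsoid $Q'$ with distinct axes.
\end{theorem}

For $n\geq2$ the lines of $K$ miss an open subset of $Q$, so this hypothesis cannot determine the whole of a smooth hypersurface. The difficulty disappears in the following two cases.

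\begin{corollary}\label{can}
Let $Q$, $K$, $\var$ be as in Theorem \ref{tbelt}. Let $\gamma$ be $\var$-close to $Q$ and rationally integrable on $K$. If $\gamma$ is analytic, or if $n=1$, then $\gamma$ is an ellipsoid.
\end{corollary}

\begin{corollary}\label{cconj}
For every ellipsoid $Q$ with distinct axes there exists an $\var>0$ with the following property. Let an analytic hypersurface $\gamma$ and an ellipsoid $Q'$ be $\var$-close to $Q$. Let $\mct_\gamma$ and $\mct_{Q'}$ be conjugate by a homeomorphism $\Pi_\gamma\to\Pi_{Q'}$ that moves each line by less than $\var$. Then $\gamma$ is an ellipsoid.
\end{corollary}

\subsection{Hamiltonian functions of deformations and their resonant harmonics}

\begin{theorem}[{\cite[p.~623]{perline}; see also \cite[Subsection 1.4]{gl}}]\label{tperl}
Let $\gamma_\var$ be a deformation of $\gamma=\gamma_0$ with normal velocity $f$. The derivative of $\mct_{\gamma_\var}^{-1}\circ\mct_\gamma$ at $\var=0$ is the Hamiltonian vector field of the function $-2\langle y,\vec N(x)\rangle f(x)$. Here $y$ is the unit directing vector of a line, $x$ is its exit point, and $\vec N$ is the exterior unit normal.
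\end{theorem}

For the graph of $\var F$ over $Q$ one has $\vec N=Ax/|Ax|$ and $f=F/|Ax|$. Hence the Hamiltonian function is
\begin{equation}\label{ham}
H=-2J\mu(x),\qquad \mu:=\frac{F}{|Ax|^2},\qquad J:=\langle Ax,y\rangle.
\end{equation}
The Joachimsthal integral $J$ is a positive constant on each torus $L_{s,\rho}$.

The torus $L_{s,\rho}$ carries angle variables $\theta\in\tor^n=\rr^n/2\pi\zz^n$ in which $\mct_Q$ is the translation by a vector $\omega(s,\rho)$; see Section 2. Let $x(\theta)$ be the exit point. For a function $\mu$ on $B_b$, for $\rho_i\leq b$ and $k\in\zz^n$, set
$$\hat\mu_k(s,\rho):=(2\pi)^{-n}\int_{\tor^n}\mu(x(\theta))\,e^{-\ii\langle k,\theta\rangle}d\theta.$$

\begin{definition}
A triple $(k,s,\rho)$ is a {\it simple resonance} if
$$\langle k,\omega(s,\rho)\rangle\in2\pi\zz,\qquad \langle k,\partial_s\omega(s,\rho)\rangle\neq0.$$
A function $\mu$ on $B_b$ is {\it non-resonant} if there is an $\eta>0$ such that $\hat\mu_k(s,\rho)=0$ for all the simple resonances with $0<s<\eta$ and $0<\rho_i\leq b$.
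\end{definition}

\begin{theorem}\label{tlin}
A real function $\mu\in L^p(B_b)$, $p>2$, is non-resonant if and only if $|Ax|^2\mu$ coincides almost everywhere with a polynomial in $x$ of degree at most two.
\end{theorem}

The proofs go as follows. In Section 3 we show that rational integrability makes the resonant coefficients much smaller than the deformation itself. In Section 4 we use the fact that for small $s$ the frequencies vary much faster than the angle variables. This lets the resonant coefficients control the derivative of $\mu$ in the direction of motion. A torus covers its belt several times, and the directions of motion on the different sheets span the tangent space. We thus get an elliptic estimate that is valid up to the boundary of the belt, and we get analyticity of non-resonant functions. In Section 5 we continue the Taylor coefficients of a non-resonant function along $E$ to the complexified ellipse. We show that they are rational, with at most simple poles at the four points where the tangent line is isotropic. This proves Theorem \ref{tlin}. Section 6 concludes by a compactness argument.

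\subsection{Historical remarks and open problems}

The planar conjecture appeared in print in H.~Poritsky's paper \cite{por}. M.~Bialy proved that only the disk has a phase cylinder foliated by non-contractible invariant curves \cite{bialy}. M.~Bialy and A.~Mironov treated centrally symmetric tables \cite{bm2}. The case of polynomial integrals was settled by them and by A.~Glutsyuk \cite{bm1,gl2}.

The local planar version was proved by A.~Avila, J.~De Simoi and V.~Kaloshin for ellipses of small eccentricity \cite{adk}, and by V.~Kaloshin and A.~Sorrentino for all ellipses \cite{ks}. They assume that there are caustics of periodic orbits with all the rotation numbers $1/q$, $q\geq3$. Integrability near the boundary was studied in \cite{hks}, and I.~Koval proved the corresponding local statement for almost every ellipse \cite{koval}. These are the results closest to ours. Two recent preprints \cite{oai} give a proof of the global planar conjecture for smooth tables with a full collar foliated by invariant curves. For $n=1$, Corollary \ref{can} covers every non-circular ellipse and uses only a compact annulus, which may be taken arbitrarily close to the boundary. We do not use any of these planar theorems.

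For $n\geq2$, M.~Berger and P.~Gruber showed that only quadrics have caustics \cite{berger,gruber}. This does not decide the question of integrability, since an invariant hypersurface in the space of lines need not consist of the lines tangent to a hypersurface. Splitting of separatrices for symmetric perturbations of ellipsoids was studied in \cite{dfr}. Averages over the invariant tori of three-dimensional Liouville tables were studied in \cite{pt}. There are also indications of flexibility: see \cite{tres} for formal integrability near a two-periodic orbit, and \cite{my} for integrable billiards in cones.

Three ideas below come from earlier work. The obstruction to the persistence of a periodic torus goes back to Poincar\'e. Comparison with a best approximating quadric, combined with interpolation, is the scheme of \cite{adk,ks}. Complex singularities were used to detect non-integrability of perturbed ellipses in \cite{dr,pr,ks}. In our setting the perturbation is not assumed to have any complex extension, and we have to construct one.

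\medskip
{\bf Open Problems.} 1) Does the local Birkhoff Conjecture hold for $n\geq2$ near ellipsoids with equal axes, for example near the sphere? 2) Can one omit the assumption that there are no critical points in $K$ from Theorem \ref{tmain}?

\section{The billiard in an ellipsoid}

The formulas of this section are classical; see \cite{mv,drbook,cr}. Throughout the paper $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Angle variables}

The Cartesian and elliptic coordinates are related by
\begin{equation}\label{cart}
x_j^2=\frac{\prod_{i=0}^n(a_j-u_i)}{\prod_{l\neq j}(a_j-a_l)};\qquad |Ax|^2=\frac{u_1\cdots u_n}{a_1\cdots a_{n+1}}\ \text{ on } Q.
\end{equation}
On the union of the belts we introduce coordinates $(\xi,\varphi)\in(-1,1)^{n-1}\times\tor^1$ by
$$u_i=a_i+(a_{i+1}-a_i)\xi_i^2\ \ (i<n),\qquad u_n=a_n+(a_{n+1}-a_n)\sin^2\varphi,$$
where $\xi_i$, $\sin\varphi$, $\cos\varphi$ have the signs of $x_i$, $x_n$, $x_{n+1}$. These coordinates are analytic, by (\ref{cart}). They identify $B_b$ with $[-b,b]^{n-1}\times\tor^1$, and we use them to identify the belts of nearby ellipsoids.

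Fix parameters (\ref{param}). Set $\la_n:=a_{n+1}$ and
$$R(u):=\prod_{j=0}^{n-1}(\la_j-u)\prod_{j=1}^{n+1}(a_j-u),\qquad R_i(u):=\frac{R(u)}{(u-a_i)(\la_i-u)},\quad 1\leq i\leq n.$$
The polynomial $R_i$ is positive on $[a_i,\la_i]$. The unit speed motion along a line of $L_{s,\rho}$ satisfies Jacobi's equations
\begin{equation}\label{jacobi}
|\dot u_i|=2\sqrt{R(u_i)}\,\prod_{l\neq i}|u_l-u_i|^{-1},\qquad i=0,\dots,n.
\end{equation}
Along a chord of $Q$ the coordinate $u_0$ goes from $0$ to $\la_0$ and back. The reflection changes only the sign of $\dot u_0$. The other coordinates oscillate: $u_i=a_i+(\la_i-a_i)\sin^2\phi_i$, with increasing $\phi_i$. The value of $\phi=(\phi_1,\dots,\phi_n)\in\tor^n$ at the exit point is a coordinate on $L_{s,\rho}$. In the chart $(\xi,\varphi)$ the exit point is
$$X_\rho(\phi):=(\rho_1\sin\phi_1,\dots,\rho_{n-1}\sin\phi_{n-1},\phi_n).$$
The map $X_\rho$ does not depend on $s$, and it is invariant under the involutions
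\begin{equation}\label{invol}
\phi_i\mapsto\pi-\phi_i,\qquad 1\leq i<n.
\end{equation}
It sends $d\phi$ to the measure with density $2^{n-1}\prod_i(\rho_i^2-\xi_i^2)^{-1/2}$ on $\{|\xi_i|<\rho_i\}$. Therefore, for $0<\rho_i\leq b$,
\begin{equation}\label{lp}
\|\mu\circ X_\rho\|_{L^1}\leq C\|\mu\|_{L^p(B_b)}\ \ (p>2),\qquad \|\mu\|_{L^p(B_b)}\leq C\|\mu\circ X_\bb\|_{L^p}\ \ (p\geq1).
\end{equation}

For a polynomial $P$ of degree less than $n$ consider the closed form
$$\beta_P:=\sum_{i=1}^n(-1)^{i-1}\frac{2P(u_i)}{\sqrt{R_i(u_i)}}\,d\phi_i$$
on $\tor^n$. If all its periods vanish, then $P$ has a root in each of the $n$ disjoint segments $[a_i,\la_i]$, so $P=0$. Hence there are unique polynomials $P_1,\dots,P_n$ for which the period of $\beta_{P_j}$ along the $\phi_i$-circle is $2\pi\delta_{ij}$. Set
\begin{equation}\label{abel}
\Theta_{s,\rho}(\phi):=\Big(\int_0^\phi\beta_{P_j}\Big)_{j=1}^n,\qquad \omega_j(s,\rho):=2\int_0^{s^2}\frac{P_j(u)\,du}{\sqrt{R(u)}}.
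\end{equation}

\begin{proposition}\label{pangle}
1) The map $\Theta_{s,\rho}$ is a diffeomorphism of $\tor^n$. In the coordinate $\theta=\Theta_{s,\rho}(\phi)$ on $L_{s,\rho}$ the reflection $\mct_Q$ is the translation by $\omega(s,\rho)$.

2) Both $\Theta_{s,\rho}(\phi)$ and $\omega(s,\rho)$ are analytic in their arguments and in the $a_j$, also at $s=0$ and at $\rho_i=0$. The first is even in $s$, and the second is odd.

3) Let $\Omega:=\partial_s\omega(0,\rho)$, and let $V=\sum_iV_i\,\partial/\partial\phi_i$ be the vector field sent to $\Omega$ by $\Theta_{0,\rho}$. Then all the $V_i$ are positive and invariant under the involutions (\ref{invol}).
\end{proposition}

\begin{proof}
The numbers $u_1,\dots,u_n$ are distinct, so the forms $\beta_{P_j}$ are pointwise independent. Thus $\Theta_{s,\rho}$ is a local diffeomorphism homotopic to the identity, and hence a diffeomorphism. Equations (\ref{jacobi}) and the identity $\sum_{i=0}^nP(u_i)\prod_{l\neq i}(u_l-u_i)^{-1}=0$ give $\beta_P=P(u_0)|du_0|/\sqrt{R(u_0)}$ along a chord. Integration proves 1).

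The forms $\beta_{P_j}$ are analytic in $(s^2,\rho)$. Set $R_0(u):=R(u)/(s^2-u)$. The substitution $u=s^2(1-v^2)$ gives
$$\omega_j=4s\int_0^1\frac{P_j}{\sqrt{R_0}}\big(s^2(1-v^2)\big)\,dv.$$
This proves 2). It also shows that $\beta_P(V)=4P(0)/\sqrt{R_0(0)}$ for every $P$, at $s=0$. By the Lagrange interpolation formula,
$$V_i=2\sqrt{\frac{R_i(u_i)}{R_0(0)}}\ \prod_{1\leq l\leq n,\ l\neq i}\frac{u_l}{|u_l-u_i|},$$
which proves 3).
\end{proof}

Up to a translation on each torus, $\theta$ coincides with the angle part of the Arnold--Liouville action-angle coordinates.

\subsection{Non-degeneracy of the frequency map}

The following fact is known; see \cite{cr,dr2}. We include a short proof.

\begin{proposition}\label{pfreq}
The map $(s,\rho)\mapsto\omega(s,\rho)$ is a local diffeomorphism on the parameter domain (\ref{param}).
\end{proposition}

\begin{proof}
On the curve $v^2=R(u)$ of genus $n$ take the ovals over $[a_i,\la_i]$ as $a$-cycles. Up to constant factors, the $P_jdu/v$ are the normalized holomorphic differentials. The $\omega_j$ are their integrals between the two points $O_\pm$ over $u=0$. Let $\Xi=D(u)du/(uv)$, $\deg D\leq n$, be the differential with residues $\pm1$ at $O_\pm$ and zero $a$-periods. By the reciprocity law, its $b$-periods are constant multiples of the $\omega_j$. The real polynomial $D$ has a root in each interval $(a_i,\la_i)$ and hence has no other roots. In particular, $D(\la_j)\neq0$.

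Suppose a variation $(\dot\la_0,\dots,\dot\la_{n-1})$ gives $\dot\omega=0$. The derivative $\dot\Xi$, taken at fixed $u$, then has no periods and no residues. Its only possible poles are double poles at $u=\la_j$, $j<n$, and their leading coefficients are non-zero multiples of $\dot\la_jD(\la_j)$. Thus $\dot\Xi=df$, where $f$ is odd in $v$, has at most simple poles at these points, and is regular elsewhere. Such a function has the form $f=vP(u)/\prod_{j<n}(\la_j-u)$ with a polynomial $P$. Regularity at infinity forces $P=0$. Hence $\dot\Xi=0$, and all the $\dot\la_j$ vanish.
\end{proof}

\section{Resonant harmonics of a rationally integrable billiard}

\begin{lemma}\label{lres}
Let the ellipsoid $Q$ with distinct axes, the parameters (\ref{param}) and $b\in(0,1)$ vary in compact sets, with $\rho_i\leq b$. For every $c_0>0$ there exist $C,\var_0>0$ with the following property. Let a strictly convex hypersurface $\gamma$ be the graph of a function $F$ with $\|F\|_{C^2(B_b)}\leq\var\leq\var_0$, and let $\mu=F/|Ax|^2$. Let $\gamma$ be rationally integrable on the $c_0$-neighborhood of $L_{s,\rho}$. If $(k,s,\rho)$ is a simple resonance with
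$$|\langle k,\partial_s\omega(s,\rho)\rangle|\geq c_0|k|,\qquad |k|\leq\var^{-1/8},$$
then $|\hat\mu_k(s,\rho)|\leq C\var^{5/4}$.
\end{lemma}

\begin{proof}
{\bf Step 1: choice of a periodic torus.} Set $\delta:=\var^{1/4}$. Decrease every $\rho_i$ by $2\delta$, and change $s$ by $O(\delta)$ so that $\langle k,\omega\rangle$ keeps its value. Let $k_j$ be a component of $k$ of largest modulus. Round the numbers $\omega_i/2\pi$, $i\neq j$, to multiples of $1/M$, where $M$ is an integer, and adjust $\omega_j$ to keep the value of $\langle k,\omega\rangle$. This moves $\omega$ by $O(1/M)$. By Proposition \ref{pfreq}, for a suitable $M=O(1/\delta)$ it moves the parameters by at most $\delta$.

We obtain a torus $L'=L_{s',\rho'}$ with $|s'-s|+|\rho'-\rho|=O(\delta)$ and $\rho_i'\leq b-\delta$. Its frequency $\omega'$ satisfies
$$\langle k,\omega'\rangle\in2\pi\zz,\qquad q\omega'\in2\pi\zz^n,\qquad q:=|k_j|M=O(\var^{-3/8}).$$
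In particular, $q^2\var=O(\var^{1/4})$ and $q\var=o(\delta)$. The function $\mu$ has Lipschitz constant $O(\var)$ on $B_b$, so
\begin{equation}\label{move}
|\hat\mu_k(s,\rho)-\hat\mu_k(s',\rho')|\leq C\var\delta=C\var^{5/4}.
\end{equation}

{\bf Step 2: the periodic torus persists.} Take action-angle coordinates $(\theta,I)$ in which $L'=\{I=0\}$. The matrix $\mathcal B:=\partial\omega/\partial I$ at $I=0$ is invertible. The lines with $|I|\leq c\delta$ leave $Q$ inside $B_b$, at distance at least $c\delta\gg\var$ from its boundary. Hence their reflection from $\gamma$ depends only on $F|_{B_b}$. The reflected line is a smooth function of the incident line and of the 1-jet of $F$ at the point of reflection, and this point is displaced by $O(\var)$. Thus $\mct_Q^{-1}\circ\mct_\gamma$ is $O(\var)$-close to the identity in $C^1$ on these lines. By Theorem \ref{tperl}, it changes $I$ by
\begin{equation}\label{kick}
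\pm\,\partial_\theta H+O(\var^2),
\end{equation}
with a fixed sign and with $H$ given by (\ref{ham}). The Lipschitz constant of $\partial_\theta H$ is $O(\var)$.

Consider an orbit $(\theta_j,I_j)$, $0\leq j\leq q$, of $\mct_\gamma$ that starts in the ball $|I_0|\leq C_1q\var$. We lift the angles to $\rr^n$. By induction,
\begin{equation}\label{orbit}
I_j=O(q\var),\qquad \theta_j=\theta_0+j\omega'+O(q^2\var).
\end{equation}
In the coordinates $(\theta,qI)$ the derivative of each step is
$\left(\begin{smallmatrix}1&\mathcal B/q\\0&1\end{smallmatrix}\right)+O(q\var)$.
Multiplying these matrices, we get $\partial\theta_q/\partial I_0=q(\mathcal B+O(q^2\var))$. Take $C_1$ large and then $\var_0$ small. Then for every $\theta_0$ the equation $\theta_q=\theta_0+q\omega'$ has a unique solution $I_0=I^-(\theta_0)$ in the ball, and the solution lies in its interior.

The map $\mct_\gamma^q$ sends the graph $\Gamma$ of $I^-$ onto the graph of a function $I^+$, preserving $\theta$. Reflections are exact symplectic, so $(I^+-I^-)d\theta$ is an exact form on $\tor^n$ and has a zero. Thus the closed set of fixed points of $\mct_\gamma^q$ in $\Gamma$ is non-empty. All the fixed points near one of them solve the same equation and so lie in $\Gamma$. By rational integrability and invariance of domain, this set is also open in $\Gamma$. Hence it is the whole of $\Gamma$.

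{\bf Step 3: the estimate.} Sum (\ref{kick}) along the periodic orbit starting at $(\theta,I^-(\theta))$. By (\ref{orbit}),
$$\sum_{j=0}^{q-1}\partial_\theta H(\theta+j\omega',0)=O(q^3\var^2)\qquad\text{for all }\theta.$$
Since $\langle k,\omega'\rangle\in2\pi\zz$, the $k$-th Fourier coefficient of the left-hand side is $-2\ii qJ\hat\mu_k(s',\rho')\,k$. Therefore $\hat\mu_k(s',\rho')=O(q^2\var^2)=O(\var^{5/4})$. Together with (\ref{move}), this proves the lemma.
\end{proof}

\begin{corollary}\label{cquad}
If $P$ is a real polynomial of degree at most two, then $\mu=P/|Ax|^2$ is non-resonant.
\end{corollary}

\begin{proof}
Fix a simple resonance $(k,s,\rho)$. The ellipsoid $\langle Ax,x\rangle=1+2\var P(x)$ is the graph of $\var P+O(\var^2)$. For small $\var$ its first integrals have no critical points in a fixed neighborhood of $L_{s,\rho}$. Lemma \ref{lres} gives $\var\hat\mu_k(s,\rho)=O(\var^{5/4})$. Let $\var\to0$.
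\end{proof}

\section{An elliptic estimate. Analyticity of non-resonant functions}

In this section $\rho=\bb$, and we omit it from the notation. For a function $\mu$ on $B_b$ set $g:=\mu\circ X_\bb$. Then
\begin{equation}\label{coef}
\hat\mu_k(s)=(2\pi)^{-n}\int_{\tor^n} g(\phi)\,e^{-\ii\langle k,\Theta_s(\phi)\rangle}\det D\Theta_s(\phi)\,d\phi.
\end{equation}
For $\sigma>0$ consider the cone $\mathcal C_\sigma:=\{k \ | \ |\langle k,\Omega\rangle|>\sigma|k|\}$. If $s_*>0$ is small enough, depending on $\sigma$, then
\begin{equation}\label{trans}
|\langle k,\partial_s\omega(s)\rangle|\geq\tfrac12\sigma|k|\qquad\text{for } k\in\mathcal C_\sigma,\ \ 0\leq s\leq2s_*.
\end{equation}
For such $k$ the resonant values of $s$ are simple, and consecutive ones differ by at most $4\pi/(\sigma|k|)$.

\subsection{The estimate}

\begin{lemma}\label{lell}
Given $Q$, $b$ and $\eta$, there exist $\sigma,C>0$, $s_*\in(0,\eta/2)$ satisfying (\ref{trans}), a set $S\subset\mathcal C_\sigma\cap\zz^n$, and simple resonances $(k,s_k,\bb)$, $k\in S$, with $|s_k-s_*|\leq s_*/2$, such that
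$$\|g\|_{H^1}^2\leq C\|g\|_{L^2}^2+C\sum_{k\in S}|k|^2|\hat\mu_k(s_k)|^2\qquad\text{for all }\mu\in C^1(B_b).$$
The same constants $\sigma$, $C$, $s_*$ serve for all the pairs close to $(Q,b)$.
\end{lemma}

\begin{proof}
The function $g$ and the components $V_i$ are invariant under the involutions (\ref{invol}). For $i<l$ the product $V_iV_l\,\partial_ig\,\partial_lg$ changes sign under the $i$-th involution, so its integral vanishes. Hence
$$\int|Vg|^2d\phi=\sum_i\int V_i^2|\partial_ig|^2d\phi\geq c\,\|\nabla g\|^2_{L^2}.$$
Set $\tilde g:=g\circ\Theta_{s_*}^{-1}$; its Fourier coefficients are the $\hat\mu_k(s_*)$. The map $\Theta_{s_*}$ sends $V$ to $\Omega+O(s_*^2)$. Thus for all small $s_*$,
$$\sum_k|k|^2|\hat\mu_k(s_*)|^2\leq C_1^2\sum_k\langle k,\Omega\rangle^2|\hat\mu_k(s_*)|^2,$$
with $C_1$ independent of $s_*$. Take $\sigma:=1/(2C_1)$. The terms with $k\notin\mathcal C_\sigma$ are absorbed by the left-hand side, and we get
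\begin{equation}\label{cone}
\|\nabla\tilde g\|_{L^2}^2\leq C_2\sum_{k\in\mathcal C_\sigma}|k|^2|\hat\mu_k(s_*)|^2,
\end{equation}
again with $C_2$ independent of $s_*$.

Let $S$ consist of the $k\in\mathcal C_\sigma\cap\zz^n$ with $|k|\geq8\pi/(\sigma s_*)$. For $k\in S$ choose a resonant value $s_k$ with $|s_k-s_*|\leq4\pi/(\sigma|k|)$. Write $\Theta_{s_k}\circ\Theta_{s_*}^{-1}(\theta)=\theta+\chi_k(\theta)$. Since $\Theta_s$ is even in $s$, one has $\|\chi_k\|_{C^{n+3}}\leq C|s_k^2-s_*^2|\leq Cs_*/|k|$. By (\ref{coef}),
$$\hat\mu_k(s_k)-\hat\mu_k(s_*)=(2\pi)^{-n}\int\tilde g\,e_k\,e^{-\ii\langle k,\theta\rangle}d\theta,\qquad e_k:=e^{-\ii\langle k,\chi_k\rangle}\det(1+D\chi_k)-1.$$
Here $\|e_k\|_{C^{n+2}}\leq Cs_*$, with $C$ independent of $k$ and $s_*$. Expand $e_k$ in a Fourier series and use $|k|\leq(1+|l|)(1+|k-l|)$. This gives
$$|k|\,|\hat\mu_k(s_k)-\hat\mu_k(s_*)|\leq Cs_*\sum_{l\in\zz^n}(1+|l|)^{-n-1}(1+|k-l|)\,|\hat\mu_{k-l}(s_*)|.$$
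By Young's inequality, the $\ell^2(S)$-norm of the left-hand side is at most $Cs_*\|\tilde g\|_{H^1}$. We may therefore replace $s_*$ by $s_k$ in the terms of (\ref{cone}) with $k\in S$ and absorb the error, once $s_*$ is small enough. The finitely many other terms are bounded by $C\|g\|_{L^2}^2$. All the constants are locally uniform in $(Q,b)$.
\end{proof}

\subsection{Analyticity}

We will twice use the following consequence of Jensen's formula.

\medskip
(J) {\it Let a holomorphic function on the disk $|s-s_*|\leq s_*$ be bounded by $M$ and have at least $N$ zeros in $|s-s_*|\leq s_*/2$. Then its modulus at $s_*$ is at most $2^{-N}M$.}
\medskip

\begin{lemma}\label{lan}
A non-resonant function $\mu\in L^p(B_b)$, $p>2$, is analytic in the interior of $B_b$.
\end{lemma}

\begin{proof}
By (\ref{lp}), $g$ is integrable. Formula (\ref{coef}) extends $\hat\mu_k(s)$ holomorphically to small complex $s$. Since $\im\Theta_s=O(|s|^2)$, one has $|\hat\mu_k(s)|\leq Ce^{C|k||s|^2}$.

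Fix any $\sigma>0$ and a small $s_*$. For $k\in\mathcal C_\sigma$ the function $\hat\mu_k$ has at least $\sigma s_*|k|/(4\pi)-1$ zeros in $[s_*/2,3s_*/2]$, by (\ref{trans}). By (J),
$$|\hat\mu_k(s_*)|\leq C\exp\big((Cs_*^2-c\,\sigma s_*)|k|\big).$$
Thus for small $s_*$ the Fourier coefficients of $g\circ\Theta_{s_*}^{-1}$ decay exponentially in the open cone $\mathcal C_\sigma$. Hence the analytic wave front set of this function contains no covector from $\mathcal C_\sigma$. Recall that the analytic wave front set is invariant under analytic changes of coordinates, and that it is empty only for analytic functions \cite[Sections 8.4, 8.5]{horm}.

Letting $s_*\to0$ and then $\sigma\to0$, we see that every covector $\zeta$ in the analytic wave front set of $g$ satisfies $\sum_iV_i\zeta_i=0$. This set is invariant under the involutions (\ref{invol}). So the same equation holds after changing the sign of any one of $\zeta_1,\dots,\zeta_{n-1}$. Since all the $V_i$ are positive, $\zeta=0$. Therefore $g$ is analytic. Over the interior of $B_b$ the map $X_\bb$ is a local analytic diffeomorphism, and the lemma follows.
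\end{proof}

\section{Complex continuation. Proof of Theorem \ref{tlin}}

Let $\mu$ be a real non-resonant function. By Lemma \ref{lan}, it is analytic near the principal ellipse $E$, where $x'=(x_1,\dots,x_{n-1})$ and $\varphi$ are coordinates on $Q$. Suppose that for some $d\geq0$
\begin{equation}\label{taylor}
\mu=\sum_{|m|=d}\mu_m(\varphi)\,x'^m+O(|x'|^{d+1}),\qquad m\in\zz_{\geq0}^{n-1}.
\end{equation}
For $n=1$ this means that $d=0$, $m=0$ and $\mu_0=\mu$. In this section we write
$$u:=u_n=a_n+(a_{n+1}-a_n)\sin^2\varphi,\qquad \la:=s^2.$$

\begin{proposition}\label{ptrig}
Each function $u\mu_m$ is a trigonometric polynomial in $\varphi$ of degree at most $2-d$. It vanishes if $d>2$.
\end{proposition}

We fix $m$ and prove this proposition in the next four subsections.

\subsection{Reduction to the principal ellipse}

Put $\rho=0$ in the formulas of Section 2, and set $\Lambda(u):=\prod_{i<n}(a_i-u)$. Then
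$$R(u)=(\la-u)(a_n-u)(a_{n+1}-u)\Lambda(u)^2.$$
For $i<n$ the coefficient of $d\phi_i$ in $\beta_{P_j}$ is constant and so equals $\delta_{ij}$. This gives
\begin{equation}\label{pnorm}
P_j(a_i)=0\ \ (j\neq i),\qquad \Big(\frac{2P_i(a_i)}{\Lambda'(a_i)}\Big)^2=(a_i-\la)(a_n-a_i)(a_{n+1}-a_i).
\end{equation}
In particular, $2P_n/\Lambda$ is a constant $\kappa=\kappa(\la)$. The angle variables become $\theta_n=t(\varphi)$ and $\theta_i=\phi_i+S_i(\varphi)$, with periodic functions $S_i$. Here
\begin{equation}\label{dt}
dt=\frac{\kappa\,d\varphi}{\sqrt{u-\la}},\qquad \frac{2\pi}{\kappa}=\int_0^{2\pi}\frac{d\varphi}{\sqrt{u-\la}},\qquad dS_i=\frac{P_i(u)}{P_n(u)}\,dt.
\end{equation}
Note that $\kappa'(\la)<0$. Set
$$\alpha:=\omega_n(s,0),\qquad\nu:=\sum_{i<n}m_i\omega_i(s,0),\qquad \mathcal P(u):=\sum_{i<n}m_i\frac{P_i(u)}{P_n(u)}.$$
By (\ref{abel}),
\begin{equation}\label{alnu}
(\alpha,\nu)=\int_0^\la\frac{\kappa\cdot(1,\mathcal P(u))\,du}{\sqrt{(\la-u)(a_n-u)(a_{n+1}-u)}}.
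\end{equation}
We decrease $\eta$ so that $\partial_s\alpha>0$ and $\alpha<\pi$ for $0\leq s\leq\eta$. Define
$$\psi_i^\pm:=\sqrt{u-a_i}\;e^{\mp\ii S_i},\qquad\Psi^\pm:=\prod_{i<n}(\psi_i^\pm)^{m_i},\qquad c_l^\pm(s):=\frac1{2\pi}\int_0^{2\pi}\mu_m\Psi^\pm e^{\ii lt}dt.$$
Thus $\mu_m\Psi^\pm=\sum_lc_l^\pm e^{-\ii lt}$.

\begin{lemma}\label{lzero}
There is an $l_0$ such that $c_l^\pm(s)=0$ whenever $l\geq l_0$, $0<s<\eta$ and $\pm\nu-l\alpha\in2\pi\zz$.
\end{lemma}

\begin{proof}
Take $\rho=(\varrho,\dots,\varrho)$ and $k=(\pm m,-l)$. By (\ref{cart}), on the torus $L_{s,\rho}$ one has
$$x_i=C_i\,\varrho\sqrt{u-a_i}\,\sin(\theta_i-S_i)+O(\varrho^2),\qquad C_i>0,\quad i<n,$$
where $u$ and $S_i$ are evaluated at $t=\theta_n$. Substitute this into (\ref{taylor}). Any other multi-index of degree $d$ has some component smaller than the corresponding $m_i$, so its leading term does not contain the harmonic $k$. Hence
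$$\hat\mu_k(s,\rho)=C_m^\pm\varrho^d\,c_l^\pm(s)+O(\varrho^{d+1}),\qquad C_m^\pm\neq0.$$
For large $l$ the derivative $\partial_s(\pm\nu-l\alpha)$ has no zeros on $[0,\eta]$. Each value of $s$ in the lemma is then a limit of simple resonances for $k$, as $\varrho\to0$. Divide by $\varrho^d$ and pass to the limit.
\end{proof}

We now pass to the complex variable $z=e^{\ii\varphi}$, in which
$$u=a_n-\tfrac14(a_{n+1}-a_n)(z-z^{-1})^2.$$
On $(0,1]$ the function $u$ increases from $-\infty$ to $a_n$. Let $z_\la\in(0,1)$ be the point where $u=\la$; in particular, $u(\pm z_0)=0$. The elliptic integral $t=t_s(z)$ maps the first quarter of the unit disk conformally onto a rectangle. It sends the points $1$, $\ii$, $0$, $z_\la$ to the vertices $0$, $\frac\pi2$, $\frac\pi2+\ii Y$, $\ii Y$, where $Y=Y(\la)>0$. By symmetry, it maps the slit disk $\{|z|\leq1\}\setminus[-z_\la,z_\la]$ onto the cylinder $\{0\leq\im t<Y\}\subset\cc/2\pi\zz$. The inverse $z(t)$ is an elliptic function of order two.

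\begin{lemma}\label{lpsi}
The functions $\Psi^\pm$ are meromorphic in $t\in\cc/2\pi\zz$ and depend holomorphically on $\la$. They have poles only at $z=0,\infty$, of order exactly $d$. They vanish only where $u\in\{a_1,\dots,a_{n-1}\}$, and they have no common zeros.
\end{lemma}

\begin{proof}
By (\ref{dt}),
$$dS_i=\frac{2P_i(u)}{\Lambda(u)}\cdot\frac{du}{2\sqrt{(u-\la)(u-a_n)(a_{n+1}-u)}}.$$
On the $t$-cylinder this form has poles only where $u=a_i$. By (\ref{pnorm}), they are simple, with residues $\pm\ii/2$. Thus $d\log\psi_i^\pm$ has residue $0$ or $1$ at these points, has residue $-1$ at $z=0,\infty$, and is regular elsewhere. So $\psi_i^\pm$ is meromorphic. Since $\psi_i^+\psi_i^-=u-a_i$ has simple zeros, only one factor vanishes at each of them. Finally, the $a_i$ are distinct.
\end{proof}

\subsection{Continuation to the slit disk}

\begin{lemma}\label{lslit}
The function $\mu_m$ extends holomorphically to $\mathcal D:=\{|z|\leq1\}\setminus[-z_0,z_0]$.
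\end{lemma}

\begin{proof}
Let $y$ be the largest number in $(0,Y(0)]$ such that $\mu_m$ extends to $\{z\in\mathcal D \ | \ \im t_0(z)<y\}$. Suppose $y<Y(0)$. On compact subsets of $\mathcal D$ one has $t_s=t_0+O(|s|^2)$ for small complex $s$, and $\Psi^\pm$ are holomorphic in $(z,s)$.

Take a small $s_*>0$ and move the contour defining $c_l^\pm$ to the curve $\im t_0=y-s_*^2$. For $l>0$ and $|s|\leq2s_*$ we get
$$|c_l^\pm(s)|\leq C(s_*)\,e^{-l(y-Cs_*^2)},$$
where the constant in the exponent does not depend on $s_*$. By Lemma \ref{lzero}, for large $l$ the function $c_l^\pm$ has at least $cs_*l$ zeros in $[s_*/2,3s_*/2]$. If $s_*$ is small enough, (J) yields $|c_l^\pm(s_*)|\leq C(s_*)e^{-l(y+c's_*)}$, with $c'>0$ independent of $s_*$.

Thus for $s=s_*$ both functions $\mu_m\Psi^\pm$ extend to the region $0\leq\im t_{s_*}<y+c's_*$. So does $\mu_m$, since $\Psi^\pm$ have no common zeros. For small $s_*$ this region contains $\{\im t_0<y+c's_*/2\}$, which contradicts the choice of $y$.
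\end{proof}

\subsection{Continuation across the slit}

From now on we take $\alpha$ as the parameter instead of $s$. It varies in a small complex disk $\Delta$, centered at the value $\alpha_*\in(0,\pi)$ corresponding to some $s\in(0,\eta)$. Set $w:=t-\ii Y(\la)$ and write $z=Z(w)=Z(w,\alpha)$. Then $Z(-w)=Z(w)$ and $Z(w+\pi)=-Z(w)$. For real $\alpha$ the function $Z$ decreases from $z_\la$ to $-z_\la$ on $[0,\pi]$. By (\ref{dt}),
\begin{equation}\label{ode}
(\partial_wZ)^2=\kappa^{-2}Z^2(\la-u(Z)).
\end{equation}
Formula (\ref{alnu}) now says that
\begin{equation}\label{ends}
Z(\pm\alpha/2)=z_0,\qquad \nu=\int_{-\alpha/2}^{\alpha/2}\mathcal P(u(Z(w)))\,dw.
\end{equation}

The preimages of a point $p\in[-z_0,z_0]$ near the real $w$-axis are $\pm w_p(\alpha)$ modulo $2\pi$, where
$$w_p(\alpha):=\frac\pi2-\int_0^p\frac{\kappa\,dz}{\sqrt{z^2(\la-u(z))}}.$$
Let $\Sigma_\alpha\subset\cc/2\pi\zz$ be the set of all these preimages. Since $\kappa'(\la)<0$, one has $\partial_\alpha\partial_pw_p>0$ at $\alpha_*$. Hence, for small $\Delta$ and non-real $\alpha\in\Delta$, the ratio $\im w_p/\im\alpha$ is strictly increasing in $p$. By (\ref{ends}), $w_{z_0}=\alpha/2$ and $w_{-z_0}=\pi-\alpha/2$, so the extreme values of the ratio are $\pm\frac12$. We have proved the following.

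\medskip
{\bf Claim.} {\it The set $\Sigma_\alpha$ lies in the strip $|\im w|\leq\frac12|\im\alpha|$. If $\im\alpha>0$, it meets the lower boundary of this strip only at $-\alpha/2$ and $\pi-\alpha/2$.}
\medskip

By Lemmas \ref{lpsi} and \ref{lslit}, there is a $\delta>0$ such that
$$h(w,\alpha):=\mu_m(Z(w,\alpha))\,\Psi^+$$
is holomorphic for $|\im w|<2\delta$, $w\notin\Sigma_\alpha$, and $\alpha$ near $\overline\Delta$. We take the radius of $\Delta$ much smaller than $\delta$.

\begin{lemma}\label{lacross}
Consider $h$ for real $\alpha$ close to $\alpha_*$ and $\im w<0$.

1) It continues holomorphically across every real point $w\notin\pm\alpha/2+\pi\zz$.

2) The function $e^{\ii\nu}h(w+\alpha/2,\alpha)+h(w-\alpha/2,\alpha)$ extends holomorphically in $(w,\alpha)$ to neighborhoods of $(0,\alpha_*)$ and $(\pi,\alpha_*)$.
\end{lemma}

\begin{proof}
For $-2\delta<\im w<-\frac12|\im\alpha|$ write $h=\sum_lh_l(\alpha)e^{-\ii lw}$. The $h_l$ are holomorphic in $\alpha$, and for real $\alpha$ they equal $c_l^+e^{lY}$. By the Claim, for every small $\epsilon>0$,
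\begin{equation}\label{hl}
|h_l(\alpha)|\leq C_\epsilon\exp\big(l(\tfrac12|\im\alpha|+\epsilon)\big),\qquad l>0,\ \ \alpha\in\Delta.
\end{equation}
The sum $h^0$ of the terms with $l<l_0$ is holomorphic for $\im w>-\delta$.

We solve a cohomological equation for the remaining terms. Increasing $l_0$, we may assume that for $l\geq l_0$ the function $\vartheta_l(\alpha):=(\nu-l\alpha)/2$ is injective on $\Delta$. It commutes with complex conjugation, so the zeros of $\sin\vartheta_l$ are real and simple. By Lemma \ref{lzero}, the quotient
$$G_l:=\frac{h_l}{2\ii\sin\vartheta_l}$$
is holomorphic on $\Delta$. Where the distance from $\vartheta_l$ to $\pi\zz$ is at least one, we have $|\sin\vartheta_l|\geq c\exp(\frac12l|\im\alpha|)$, and (\ref{hl}) gives $|G_l|\leq C_\epsilon e^{l\epsilon}$. The rest of $\Delta$ is covered by disjoint topological disks of diameter $O(1/l)$. By the maximum principle, the bound holds on all of $\Delta$, after $\Delta$ is slightly decreased. Hence
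$$G(w,\alpha):=\sum_{l\geq l_0}G_l(\alpha)e^{-\ii lw}$$
is holomorphic on $\{\im w<0\}\times\Delta$. By construction,
\begin{equation}\label{cohom}
e^{\ii\nu/2}G(w+\alpha/2,\alpha)-e^{-\ii\nu/2}G(w-\alpha/2,\alpha)=(h-h^0)(w,\alpha).
\end{equation}

Let $w_*$ be real, $w_*\notin\pi\zz$, and let $\im\alpha>0$. Equation (\ref{cohom}) expresses $G(w,\alpha)$ through $G(w-\alpha,\alpha)$ and $(h-h^0)(w-\alpha/2,\alpha)$. The first is holomorphic near $w=w_*$, since $\im(w_*-\alpha)<0$. So is the second, since $w_*-\alpha/2\notin\Sigma_\alpha$ by the Claim. Thus $G$ extends to $\{|w-w_*|<4\tau\}\times\Delta'$ for some $\tau>0$ and some closed disk $\Delta'\subset\Delta$.

Following Hartogs, expand $G$ in powers of $w-(w_*-\ii\tau)$. The $j$-th coefficient is $O((2\tau)^{-j})$ on $\Delta'$, and it is $O((\tau-\epsilon)^{-j})$ on $\Delta$ for every small $\epsilon>0$. By the two constants theorem, the radius of convergence exceeds $\tau$, locally uniformly on $\Delta$. Hence $G$ extends to a neighborhood of $\{w_*\}\times\Delta$.

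Statement 1) now follows from (\ref{cohom}). Up to terms coming from $h^0$, the function in 2) equals
$$e^{3\ii\nu/2}G(w+\alpha,\alpha)-e^{-\ii\nu/2}G(w-\alpha,\alpha).$$
Since $\alpha_*\notin\pi\zz$, this proves 2).
\end{proof}

\subsection{The endpoints of the slit. Proof of Proposition \ref{ptrig}}

\begin{lemma}\label{lpole}
The function $\mu_m$ extends from $\mathcal D$ meromorphically to full neighborhoods of $\pm z_0$, with at most simple poles at these points.
\end{lemma}

\begin{proof}
We treat $z_0$ by working near $w=0$. The point $-z_0$ is treated in the same way near $w=\pi$.

Choose a holomorphic branch of $\prod_{i<n}(u-a_i)^{m_i/2}$ near the segment $[z_0,z_\la]$, where it has no zeros. Let $\chi(\zeta)$ be its product with $\mu_m$, evaluated at $z=z_0+\zeta$. The function $\chi$ is holomorphic in a small disk slit along the negative axis, and it does not depend on $\alpha$.

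Take $\zeta:=Z(w-\alpha/2)-z_0$ as a local coordinate instead of $w$, and set $\iota(\zeta,\alpha):=Z(w+\alpha/2)-z_0$. Since $Z$ is even, equation (\ref{ode}) gives
\begin{equation}\label{iota}
\iota=-\zeta+\iota_2\zeta^2+O(\zeta^3),\qquad \iota_2=\frac{\partial_w^2Z}{(\partial_wZ)^2}\Big|_{w=\alpha/2}=\frac1{z_0}-\frac{u'(z_0)}{2\la}.
\end{equation}
In particular, $\partial_\alpha\iota_2\neq0$. By the definition of $\Psi^+$, Statement 2) of Lemma \ref{lacross} says that for $\im\zeta<0$ and real $\alpha$
\begin{equation}\label{rel}
M(\zeta,\alpha)\,\chi(\iota(\zeta,\alpha))+\chi(\zeta)=\text{a function holomorphic near }(0,\alpha_*).
\end{equation}
Here
$$M=\exp\Big(\ii\nu-\ii\int_{w-\alpha/2}^{w+\alpha/2}\mathcal P(u(Z(w')))\,dw'\Big).$$
The function $M$ is even in $w$, and it equals $1$ at $w=0$, by (\ref{ends}). So $M=1+O(\zeta^2)$ for all $\alpha$.

Differentiate (\ref{rel}) in $\alpha$ at fixed $\zeta$. The second term disappears, and we find that
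$$M\,\partial_\alpha\iota\cdot\chi'(\iota)+\partial_\alpha M\cdot\chi(\iota)$$
is holomorphic at $\zeta=0$. By (\ref{iota}), $\partial_\alpha\iota$ has a zero of order exactly two, while $\partial_\alpha M=O(\zeta^2)$. Take $\iota$ as the variable and rename it $\zeta$. We obtain a linear equation
$$\chi'+f_1(\zeta)\chi=\zeta^{-2}f_2(\zeta),$$
with $f_1$, $f_2$ holomorphic at $0$. It holds in a half-disk and hence in the slit disk. Its solutions have the form
$$\chi=f_3(\zeta)\big(C_1\zeta^{-1}+C_2\log\zeta+f_4(\zeta)\big),\qquad C_1,C_2\in\cc,$$
with $f_3$, $f_4$ holomorphic and $f_3(0)=1$. Substitute this into (\ref{rel}). Since $\log(\iota/\zeta)$ is holomorphic at $0$, the left-hand side is a meromorphic function plus $C_2(2+O(\zeta))\log\zeta$. Hence $C_2=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ptrig}]
The map $Z$ sends each of the intervals $\pm(\alpha/2,\pi-\alpha/2)$ diffeomorphically onto $(-z_0,z_0)$. They correspond to the two sides of the slit. On these intervals $\Psi^+$ has no zeros, and it has a pole of order $d$ at $z=0$. By Statement 1) of Lemma \ref{lacross}, $\mu_m$ continues holomorphically across $(-z_0,z_0)$ from each side, and both continuations vanish at $0$ to order at least $d$. By Lemma \ref{lpole}, they agree near $z_0$, and hence everywhere.

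Thus $\mu_m$ is meromorphic in the closed unit disk, with at most simple poles at the zeros $\pm z_0$ of $u$. So $u\mu_m$ is holomorphic there except at $0$, where it is $O(|z|^{d-2})$. It is real on the unit circle. By the reflection principle, it is a Laurent polynomial of degree at most $2-d$, and it vanishes if $d>2$.
\end{proof}

\subsection{Proof of Theorem \ref{tlin}}

One implication is Corollary \ref{cquad}. Conversely, let $\mu$ be non-resonant and satisfy (\ref{taylor}). On $E$ the function $|Ax|^2$ is a constant multiple of $u$, and
$$x_n=\sqrt{a_n}\sin\varphi,\qquad x_{n+1}=\sqrt{a_{n+1}}\cos\varphi.$$
By Proposition \ref{ptrig}, there is a real polynomial $P$ of degree at most two with $|Ax|^2\mu-P=O(|x'|^{d+1})$, and one can take $P=0$ if $d>2$. The function $\mu-P/|Ax|^2$ is again non-resonant, by Corollary \ref{cquad}.

Apply this successively for $d=0,1,2,\dots$. We get a polynomial of degree at most two whose difference with $|Ax|^2\mu$ vanishes to infinite order along $E$. By Lemma \ref{lan}, this difference vanishes in the interior of $B_b$. Theorem \ref{tlin} is proved.

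\section{Proofs of Theorems \ref{tmain}, \ref{tbelt} and Corollaries \ref{can}, \ref{cconj}}

\subsection{Limits of normalized deformations}

\begin{proposition}\label{pcomp}
Let ellipsoids $Q_j$ converge to an ellipsoid $Q$ with distinct axes, let $b_j\to b\in(0,1)$, and let $\eta>0$. Let strictly convex hypersurfaces $\gamma_j$ be the graphs over $Q_j$ of functions $F_j$ that are uniformly bounded in $C^r$. Define $\mu_j$ by (\ref{ham}), and set
$$g_j:=\mu_j\circ X_{\bb_j},\qquad N_j:=\|g_j\|_{L^2(\tor^n)}.$$
Suppose that $N_j>0$ and $N_j\to0$. Suppose also that every compact family of tori $L_{s,\rho}$ of $Q$ with $0<s<\eta$, $0<\rho_i\leq b$ has a neighborhood on which $\gamma_j$ is rationally integrable for all large $j$.

Then a subsequence of $g_j/N_j$ converges in $L^2$ to $(P/|Ax|^2)\circ X_\bb$, where $P$ is a polynomial of degree at most two.
\end{proposition}

\begin{proof}
Set $\var_j:=\|F_j\|_{C^2(B_{b_j})}$. On the belts we have the Gagliardo--Nirenberg inequality
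$$\|F\|_{C^2}\leq C\|F\|_{L^2}^{1-\tau}\|F\|_{C^r}^{\tau},\qquad \tau=\frac{n+4}{2r+n}\leq\frac1{10}.$$
Together with (\ref{lp}), it gives $\var_j\leq CN_j^{9/10}$.

Apply Lemma \ref{lell} to $(Q_j,b_j)$. Let $A_{j,k}$, $k\in S$, be the moduli of the resonant coefficients of $\mu_j$ that occur there. The $C^r$-bound gives $A_{j,k}\leq C|k|^{-r}$. For $|k|\geq\var_j^{-1/8}$ this implies $A_{j,k}\leq C\var_j^{5/4}$. For the other $k$ the latter bound follows from Lemma \ref{lres}, if $j$ is large. A weighted geometric mean of the two bounds is
$$A_{j,k}\leq C\var_j^{9/8}|k|^{-r/10}\leq CN_j^{81/80}|k|^{-(n+4)/2}.$$
Hence $\sum_k|k|^2A_{j,k}^2=o(N_j^2)$, and Lemma \ref{lell} shows that the functions $g_j/N_j$ are bounded in $H^1(\tor^n)$. By the Rellich--Kondrachov Theorem, a subsequence converges in $L^p$ for some $p>2$. By (\ref{lp}), along this subsequence the functions
$$\tilde\mu_j(\xi,\varphi):=N_j^{-1}\mu_j(b_j\xi/b,\varphi)$$
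converge in $L^p(B_b)$ to a function $\mu$, and $g_j/N_j\to\mu\circ X_\bb$.

Let $(k,s,\rho)$ be a simple resonance of $Q$ with $0<s<\eta$, $0<\rho_i\leq b$. Since it is simple, there are simple resonances $(k,s^j,b_j\rho/b)$ of $Q_j$ with $s^j\to s$. By Lemma \ref{lres}, the corresponding coefficients of $\mu_j$ are $O(\var_j^{5/4})=o(N_j)$. On the other hand, (\ref{lp}) gives
$$N_j^{-1}\mu_j\circ X_{b_j\rho/b}=\tilde\mu_j\circ X_\rho\to\mu\circ X_\rho\quad\text{in } L^1,$$
and the angle variables converge as well. Hence $\hat\mu_k(s,\rho)=0$. Thus $\mu$ is non-resonant, and Theorem \ref{tlin} applies.
\end{proof}

\subsection{Proofs of Theorem \ref{tbelt} and Corollaries \ref{can}, \ref{cconj}}

\begin{proof}[Proof of Theorem \ref{tbelt}]
Suppose the contrary. Take increasing compact sets $K_j\subset U_\eta$ whose interiors exhaust $U_\eta$. There are hypersurfaces $\gamma_j\to Q$ in $C^r$ that are rationally integrable on $K_j$ and contain no belt $B_b(Q')$.

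Fix a small compact neighborhood of $Q$ in the space of all ellipsoids. On it the center, the axes and the coordinates $(\xi,\varphi)$ depend smoothly on the ellipsoid. For $Q'$ in this neighborhood write $\gamma_j$ as a graph over $Q'$, form the function $\mu$ by (\ref{ham}), and set $g_j[Q']:=\mu\circ X_\bb$. Let $Q_j$ minimize $\|g_j[Q']\|_{L^2}$, and let $N_j$ be the minimum.

By assumption $N_j>0$, and $N_j\leq\|g_j[Q]\|_{L^2}\to0$. Every limit of the $Q_j$ shares a belt with $Q$, so $Q_j\to Q$. Hence the functions $F_j$ representing $\gamma_j$ over $Q_j$ are bounded in $C^r$ and tend to zero in $C^1$. By Proposition \ref{pcomp}, along a subsequence
\begin{equation}\label{approx}
g_j[Q_j]=N_j\,(P/|Ax|^2)\circ X_\bb+o(N_j)\quad\text{in } L^2.
\end{equation}

Write $Q_j=\{\langle A_jx,x\rangle=1\}$ in its principal coordinates, and consider the ellipsoid
$$Q_j':=\{\langle A_jx,x\rangle=1+2N_jP(x)\}.$$
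It is the graph of $N_jP+O(N_j^2)$ over $Q_j$. Its center, axes and chart $(\xi,\varphi)$ differ from those of $Q_j$ by $O(N_j)$. Since $F_j\to0$ in $C^1$, the function representing $\gamma_j$ over $Q_j'$ equals $F_j-N_jP+o(N_j)$ in the coordinates $(\xi,\varphi)$, uniformly on the belt. By (\ref{approx}), $\|g_j[Q_j']\|_{L^2}=o(N_j)$. This contradicts the minimality of $N_j$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{can} and \ref{cconj}]
For $n=1$ the belt is the whole ellipse. A connected closed analytic hypersurface containing an open piece of an ellipsoid coincides with it. This proves Corollary \ref{can}.

For Corollary \ref{cconj}, take $K$ from Theorem \ref{tbelt} and a compact neighborhood $K'\subset U_\eta$ of $K$. For small $\var$ the ellipsoid $Q'$ is rationally integrable on $K'$, by Remark \ref{rint}, and the conjugacy sends $K$ into $K'$. Hence $\gamma$ is rationally integrable on $K$, and Corollary \ref{can} applies.
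\end{proof}

\subsection{From a belt to the whole hypersurface. Proof of Theorem \ref{tmain}}

Take $K$ and $\var$ from Theorem \ref{tbelt} with $b=\frac12$. Let $\gamma$ and its system of first integrals $\Phi$ be as in Theorem \ref{tmain}. By Remark \ref{rint} and Theorem \ref{tbelt}, $\gamma$ contains the belt $B_{1/2}(Q')$ of an ellipsoid $Q'$ with distinct axes. As the above proof shows, $Q'$ can be taken close to $Q$, so $\gamma$ is the graph of a $C^r$-smooth function $F$ over $Q'$. From now on all belts and tori are those of $Q'$.

Let $b$ be the supremum of the numbers $b'<1$ for which $F$ vanishes on $B_{b'}$. If $b=1$, then $F$ vanishes on a dense set, and $\gamma=Q'$. Suppose that $b<1$. Then $F$ and $dF$ vanish on $B_b$.

Consider the tori $L_{s,\rho}$ with $0<s<\eta'$ and $0<\rho_i\leq b$. Their lines have exit points in $B_b$, so $\mct_\gamma=\mct_{Q'}$ on them. For small $\eta'$ they lie in the collar where $\Phi$ is defined. By Proposition \ref{pfreq}, the translation has dense orbits for a dense set of parameters $(s,\rho)$. Hence $\Phi$ is constant on each of these tori. It follows that in the coordinates $(\theta,s,\rho)$ the differential $d\Phi$ does not depend on $\theta$. This is clear for $\rho_i<b$, and it extends to $\rho_i\leq b$ by continuity. So the rank of $d\Phi$ is constant on each torus, and by tameness it equals $n$. By Remark \ref{rint}, $\gamma$ is rationally integrable on an open set containing all these tori.

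Apply Proposition \ref{pcomp} with $Q_j=Q'$, $\gamma_j=\gamma$, and a sequence $b_j$ strictly decreasing to $b$. One has $N_j>0$ by the definition of $b$, and $N_j\to0$ by continuity of $F$. Thus a subsequence of $g_j/N_j$ converges in $L^2$ to a function of norm one. But $g_j$ vanishes wherever $|\sin\phi_i|\leq b/b_j$ for all $i<n$, and these sets exhaust $\tor^n$ up to measure zero. So the limit is zero, a contradiction. Therefore $b=1$ and $\gamma=Q'$. Theorem \ref{tmain} is proved.

\end{document}
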